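\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dA}{\mathbb A}
\newcommand{\dC}{\mathbb C}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dR}{\mathbb R}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\pt}{\mathrm{pt}}
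\newcommand{\tp}[1]{\prescript{\mathrm t}{}{#1}}
\newcommand{\cls}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Theta dichotomy and zero-cycles]{Theta dichotomy and zero-cycles on products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Beilinson and Bloch on the injectivity of the Albanese map, up to torsion, for zero-cycles supported on the rational points of any product of elliptic curves over $\dQ$ of analytic rank at most one. The main step is the vanishing of Kudla's special zero-cycles in the Albanese kernel of a product of two modular curves, which we deduce from the theta dichotomy for $\Sp_4$.
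\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix an abelian variety $A$ over a number field $k$. Denote by $\CH_0(A)^\pt$ the subgroup of the Chow group of zero-cycles generated by the classes $[P]$ with $P\in A(k)$. The degree and the group law give an exact sequence
\[
0\to R(A)\to\CH_0(A)^\pt\to\dZ\oplus A(k)\to0,
\]
in which $R(A)$ is generated by the classes $[P+P']-[P]-[P']+[0]$. When $A=E_1\times E_2$ is a product of two elliptic curves, $R(A)$ is the image of the homomorphism
\[
E_1(k)\otimes E_2(k)\to\CH_0(A),\qquad P_1\otimes P_2\mapsto\{P_1,P_2\}\coloneqq([P_1]-[0])\times([P_2]-[0]).
\]

Beilinson and Bloch \cite{Bei87,Blo84} conjectured that, on a smooth projective variety over a number field, every zero-cycle of degree zero with trivial Albanese image is torsion. In particular, $R(A)$ should be torsion. The analogous statement over $\dC$ is false for every abelian surface \cite{Mum68}. Our main result confirms the prediction for products of elliptic curves over $\dQ$ in the range where the rank part of the Birch and Swinnerton-Dyer conjecture is known.

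\begin{theorem}\label{th:elliptic}
Let $E_1,\dots,E_n$ be elliptic curves over $\dQ$ with $\ord_{s=1}L(s,E_i)\leq1$ for every $i$, and put $A\coloneqq E_1\times\cdots\times E_n$. Then $R(A)$ is finite. Consequently, $\CH_0(A)^\pt$ is finitely generated of rank $1+\ord_{s=1}L(s,A)$.
\end{theorem}

It will be deduced from the following theorem on modular abelian varieties, in which $\dim A$ is the smallest order of vanishing allowed by the root numbers.

\begin{theorem}\label{th:abelian}
Let $A$ be an abelian variety over $\dQ$ that is isogenous to a product of quotients of $J_0(N)$. Let $K$ be an imaginary quadratic field of odd discriminant in which every prime factor of $N$ splits. If $\ord_{s=1}L(s,A_K)=\dim A$, then $R(A_K)$ is torsion.
\end{theorem}

Now we describe the geometric result behind both theorems. For a complex point $x$ of a compactified modular curve $X$, put
\[
\cls{x}\coloneqq[x]-[c]\in\Pic^0(X_\dC)_\dQ,
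\]
where $c$ is a cusp on the connected component of $x$. This does not depend on $c$, by the Manin--Drinfeld theorem \cite{Dri73}.

\begin{theorem}\label{th:cm}
Let $X_1$ and $X_2$ be modular curves of arbitrary levels. Let $x_1\in X_1(\Qbar)$ and $x_2\in X_2(\Qbar)$ be CM points with the same CM field. Then for every subfield $k\subseteq\dQ^\ab$, we have
\[
\sum_{(y_1,y_2)\in\Gal(\Qbar/k)\cdot(x_1,x_2)}\cls{y_1}\times\cls{y_2}=0\quad\text{in }\CH_0((X_1\times X_2)_\dC)_\dQ.
\]
\end{theorem}

We also obtain results for two elliptic curves of arbitrary rank, concerning points over larger fields.

\begin{corollary}\label{co:fields}
Let $E_1$ and $E_2$ be elliptic curves over $\dQ$.
\begin{enumerate}
\item Let $\Gamma_i\subseteq E_i(\Qbar)$ be the subgroup generated by the rational points of all quadratic twists of $E_i$ of analytic rank at most one. Then $\Gamma_i$ has infinite rank, and $\{P_1,P_2\}=0$ in $\CH_0((E_1\times E_2)_{\Qbar})$ for all $P_i\in\Gamma_i$. The points of the Kummer surface of $E_1\times E_2$ that come from $\Gamma_1\times\Gamma_2$ are all rationally equivalent over $\dC$.

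\item Suppose that neither curve has complex multiplication. Let $N$ be the product of the conductors, $K$ a field as in Theorem \ref{th:abelian}, and $\chi$ a ring class character of $K$ of conductor prime to $N$. If both $L(s,E_{i,K},\chi)$ have a simple zero at $s=1$, then $\{\;,\;\}$ vanishes on $E_1(K^\ab)_\dC^\chi\otimes E_2(K^\ab)_\dC^{\chi^{-1}}$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{re:history}
We comment on earlier work and on the scope of these results.
\begin{enumerate}
\item The finiteness of $R(A)$ for a product of elliptic curves is \cite[Conjecture~1.5]{GL22}. For two curves of rank one, it is elementary when the curves are isogenous. Prasanna and Srinivas established it for two non-isogenous pairs using Heegner points, in unpublished work reported in \cite{Lov20,GL22}. Love \cite{Lov20} treated pairs in a special family. Gazaki and Love \cite{GL22,GL23} obtained many more relations from hyperelliptic curves; for instance, they verify 2602 of 4950 tested pairs of rank one curves with full rational $2$-torsion. These methods require either special geometry or a search for each pair, whereas Theorem \ref{th:elliptic} covers all pairs of analytic rank one.

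\item Gazaki and Love also verify some pairs of rank two and three, which Theorem \ref{th:elliptic} does not cover. Nor do we treat arbitrary closed points: the full conjecture for $E_1\times E_2$ remains open.

\item Theorem \ref{th:abelian}, Theorem \ref{th:cm} and Corollary \ref{co:fields}(2) rest on published results only. Theorem \ref{th:elliptic} and Corollary \ref{co:fields}(1) use in addition two results that are at present in preprint form: Smith's theorem on Selmer groups of quadratic twists \cite{Smi25}, and the rank zero $2$-converse theorem \cite{OAI26,BT26}. They serve only to find a field $K$ as in Theorem \ref{th:abelian} (Proposition \ref{pr:twist}). For given curves, such a field can also be certified by computing finitely many $L$-values.

\item The generating series that we use is due to Kudla \cite{Kud97}, and its modularity to Borcherds, W.~Zhang, and Bruinier--Raum \cite{Bor99,Zha09,BR15}. Consequences of the Beilinson--Bloch conjecture for the series of zero-cycles are discussed in \cite{BRZ24}. Other predicted vanishing results on powers of Shimura curves, for the modified diagonal and the Faber--Pandharipande cycle, are obtained in \cite{QZ23,Qiu24}.

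\item The automorphic input, Proposition \ref{pr:pole}, is a form of the known parity condition on Yoshida lifts \cite{Yos80,Rob01}. The new point is its use to produce rational equivalences.
\end{enumerate}
\end{remark}

Our starting point is the work of Liu \cite{Liu22} on the theta dichotomy for representations of root number $-1$. It supplies local input for the arithmetic theta lifting, with which Li and Liu \cite{LL21} construct nonzero cycles predicted by Beilinson and Bloch. The modular forms attached to special cycles are \emph{incoherent}: they behave like theta series of an indefinite space at the finite places, and of a definite space at infinity. In the equal rank setting of \cite{LL21}, this corresponds to a central zero of the standard $L$-function.

We use the same incoherence to show that cycles vanish. The product of two modular curves is a Shimura variety for a quadratic space of signature $(2,2)$. If a special zero-cycle were nonzero in the Albanese kernel, we would obtain a Siegel cusp form of genus two and weight two whose standard $L$-function is $\zeta(s)L(s,\sigma_1\times\sigma_2)$, for two cusp forms $\sigma_1,\sigma_2$ on $\GL_2$. The pole at $s=1$ forces this form to come from a quadratic space over $\dQ$, and the theta dichotomy shows that there is no such space.

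\subsubsection*{Notations and conventions}

\begin{itemize}
\item We regard $\Qbar$ as a subfield of $\dC$. We write $\dA$ and $\dA_f$ for the ad\`eles and finite ad\`eles of $\dQ$, and $\fH^\pm=\fH^+\sqcup\fH^-$ for $\dC\setminus\dR$.
\item For an abelian group $B$, we put $B_\dQ\coloneqq B\otimes\dQ$ and $B_\dC\coloneqq B\otimes\dC$. Extension of the base field is injective on Chow groups tensored with $\dQ$ \cite[Appendix to Lecture~1]{Blo80}, so that we may always check vanishing over $\dC$.
\item For a totally disconnected space $W$, $\cS(W)$ is the space of locally constant compactly supported complex functions on $W$.
\item We put $G\coloneqq\Sp_4$. Weil representations are taken with respect to the character $\psi$ of $\dQ\backslash\dA$ with $\psi_\infty(x)=e^{2\pi ix}$.
\item A \emph{weight two representation} is a unitary cuspidal automorphic representation of $\GL_2(\dA)$ generated by a holomorphic newform of weight two, of any level and character.
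\end{itemize}

\section{Modular surfaces and the Albanese kernel}\label{ss:surface}

In this section, we construct the Hecke eigenfunctionals that detect the Albanese kernel.

For an open compact subgroup $U\subseteq\GL_2(\dA_f)$, we have the modular curve $Y_U$ over $\dQ$ with
\[
Y_U(\dC)=\GL_2(\dQ)\backslash\fH^\pm\times\GL_2(\dA_f)/U,
\]
and its compactification $X_U$. Let $f\colon X_{U'}\to X_U$ be a morphism of the form $[z,g]\mapsto[z,gh]$. Since the cusps of $X_{U'}$ are exactly the points above the cusps of $X_U$, we have
\begin{equation}\label{eq:functorial}
f_*\cls{x'}=\cls{f(x')},\qquad f^*\cls{x}=\sum_{f(x')=x}e_{x'}\cls{x'},
\end{equation}
where $e_{x'}$ is the ramification index.

Until the end of Section \ref{ss:dichotomy}, we fix an integer $N\geq3$ and let $U\subseteq\GL_2(\widehat\dZ)$ be the principal congruence subgroup of level $N$. We write $Y$ and $X$ for the complex curves attached to $U$. Their connected components $Y_\alpha\subseteq X_\alpha$ are indexed by $\dQ^\times\backslash(\{\pm1\}\times\dA_f^\times)/\det U$, through the sign of $\operatorname{Im}z$ and $\det g$.

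Let $\cH$ be the restricted tensor product of the spherical Hecke algebras of $\GL_2(\dQ_p)$ for $p\nmid N$. We view a zero-cycle on a Shimura variety as a finitely supported function of $[z,g]$, on which Hecke operators act by right convolution in $g$. This is the usual action by correspondences.

\begin{lem}\label{le:projector}
The assignment $(x,y)\mapsto\cls{x}\times\cls{y}$ induces an $\cH\otimes\cH$-linear map
\[
\partial\colon\CH_0(Y\times Y)_\dC\to\CH_0(X\times X)_\dC
\]
that respects the decompositions according to connected components. Its image $\cT$ is a direct sum of subspaces $\cT[\sigma_1,\sigma_2]$, indexed by pairs of weight two representations unramified outside $N$, on which $\cH\otimes\cH$ acts by the Hecke character of $\sigma_1\boxtimes\sigma_2$.
\end{lem}

\begin{proof}
Choose a cusp $c_\alpha\in X_\alpha$ for every $\alpha$. The map $x\mapsto\cls{x}$ is the action of the correspondence $\Delta_X-\sum_\alpha X_\alpha\times\{c_\alpha\}$. Thus the assignment is the action of a correspondence on $X\times X$, and it respects rational equivalence. It kills $(x,y)$ whenever $x$ or $y$ is a cusp. By the localization sequence, it factors through $\CH_0(Y\times Y)_\dC$. It commutes with Hecke operators by \eqref{eq:functorial}.

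Let $J$ be the product of the Jacobians of the $X_\alpha$. The algebra $\cH$ acts on $\Pic^0(X)_\dC=J(\dC)_\dC$ through $\End(J)_\dC$, which embeds into $\End(H^1(X,\dC))$. By the Eichler--Shimura isomorphism, the image of $\cH$ is semisimple, and its characters come from weight two representations. Hence $\Pic^0(X)_\dC$ is a direct sum of eigenspaces with these characters. As $\cT$ is a quotient of $\Pic^0(X)_\dC\otimes_\dC\Pic^0(X)_\dC$, the lemma follows.
\end{proof}

Now put $V\coloneqq\Mat_2(\dQ)$, with the quadratic form $\det$ and the bilinear form $(x,y)\coloneqq\det(x+y)-\det x-\det y$. It is split of signature $(2,2)$. We have
\[
H\coloneqq\GSpin(V)=\{(h_1,h_2)\in\GL_2\times\GL_2\mid\det h_1=\det h_2\},
\]
acting by $x\mapsto h_1xh_2^{-1}$. The map $H\to\SO(V)$ is surjective on points over every field containing $\dQ$, and its kernel is the diagonal group of scalars.

The symmetric domain of $V$ is $\cD\coloneqq(\fH^+\times\fH^+)\sqcup(\fH^-\times\fH^-)$. The point $z=(z_1,z_2)$ corresponds to the isotropic line of $V_\dC$ spanned by $\left(\begin{smallmatrix}z_1&-z_1z_2\\1&-z_2\end{smallmatrix}\right)$. An invertible matrix $x\in V$ is orthogonal to this line, written $x\perp z$, if and only if $x\cdot z_2=z_1$. Put $U_H\coloneqq H(\dA_f)\cap(U\times U)$ and
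\[
M\coloneqq H(\dQ)\backslash\cD\times H(\dA_f)/U_H.
\]
For $p\nmid N$, let $\cH_{H,p}$ be the Hecke algebra of $H(\dQ_p)$ with respect to $H(\dZ_p)$.

\begin{lem}\label{le:functional}
We have
\begin{enumerate}
\item The natural map identifies $M$ with the open and closed subvariety $\coprod_\alpha Y_\alpha\times Y_\alpha$ of $Y\times Y$.

\item Let $Z\in\CH_0(M)_\dC$ satisfy $\partial Z\neq0$. Then there exist weight two representations $\sigma_1,\sigma_2$ and a linear functional $\ell$ on $\CH_0(M)_\dC$ such that $\ell(Z)\neq0$ and
\begin{equation}\label{eq:eigen}
\ell\circ a=\lambda_p(a)\,\ell\qquad\text{for all $p\nmid N$ and $a\in\cH_{H,p}$}.
\end{equation}
Here $\lambda_p$ is the character by which $\cH_{H,p}$ acts on the spherical vector of $\sigma_{1,p}\boxtimes\sigma_{2,p}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the image of $M$ is contained in $\coprod_\alpha Y_\alpha\times Y_\alpha$. Conversely, every point of $Y_\alpha\times Y_\alpha$ has the form $([z_1,g],[z_2,g])$ with $z_i\in\fH^+$, and so comes from $M$. Suppose that two elements of $\cD\times H(\dA_f)$ differ by $(\gamma_1,\gamma_2)\in\GL_2(\dQ)^2$ and $(u_1,u_2)\in U^2$. Then $\det\gamma_1/\det\gamma_2=\det u_2/\det u_1$ is a positive rational number in $\widehat\dZ^\times$, hence equals $1$. So the two elements define the same point of $M$.

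For (2), put $U_p\coloneqq\GL_2(\dZ_p)$. By the Cartan decomposition, $\cH_{H,p}$ is spanned by the double cosets of pairs $h$ of diagonal matrices. The natural map
\[
H(\dZ_p)hH(\dZ_p)/H(\dZ_p)\to U_p^2hU_p^2/U_p^2
\]
is injective. It is also surjective, since $U_p^2$ is the product of $H(\dZ_p)$ and its own diagonal subgroup. Thus the operator of $h$ on $\CH_0(M)_\dC$ is the restriction of the operator of $U_p^2hU_p^2$ on $\CH_0(Y\times Y)_\dC$, and the latter acts on $\cT[\sigma_1,\sigma_2]$ by the corresponding value of $\lambda_p$. By Lemma \ref{le:projector}, $\partial Z$ has a nonzero component in some $\cT[\sigma_1,\sigma_2]$. We take for $\ell$ the composition of $\partial$, the projection to this summand, and a linear functional that does not kill this component.
\end{proof}

\section{Special cycles and the generating series}\label{ss:special}

In this section, we recall the modularity of special zero-cycles on $M$, and relate them to Galois orbits of CM points.

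For $x=(x_1,x_2)\in V^2$, put $T(x)\coloneqq\tfrac12((x_i,x_j))_{i,j}\in\Sym_2(\dQ)$. Let $\omega$ be the Weil representation of $G(\dA_f)\times H(\dA_f)$ on $\cS(V(\dA_f)^2)$. We have $\omega(h)\phi(x)=\phi(h^{-1}x)$ for $h\in H(\dA_f)$, and the Siegel parabolic subgroup acts by
\begin{equation}\label{eq:weil}
\omega\begin{pmatrix}a&\\&\tp{a}^{-1}\end{pmatrix}\phi(x)=|\det a|^2\phi(xa),\qquad
\omega\begin{pmatrix}1&b\\&1\end{pmatrix}\phi(x)=\psi(\tr bT(x))\phi(x).
\end{equation}
Put $\cS\coloneqq\cS(V(\dA_f)^2)^{U_H}$, which is stable under $G(\dA_f)$.

\begin{definition}[\cite{Kud97}]
For $T\in\Sym_2(\dQ)$ positive definite and $\phi\in\cS$, the \emph{special cycle} $Z(T,\phi)$ is the zero-cycle on $M$ whose multiplicity at $[z,h]$ is
\[
\sum_{\substack{x\in V^2,\ T(x)=T\\x_1\perp z,\ x_2\perp z}}\phi(h^{-1}x).
\]
\end{definition}

It is immediate from the definition that
\begin{equation}\label{eq:hecke}
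a\cdot Z(T,\phi)=Z(T,\omega(a)\phi)\qquad\text{for $p\nmid N$ and $a\in\cH_{H,p}$}.
\end{equation}
For a linear functional $\ell$ on $\CH_0(M)_\dC$, $\phi\in\cS$, and $g=g_\infty g_f\in G(\dA)$, put
\[
F_{\ell,\phi}(g)\coloneqq\det(ci+d)^{-2}\sum_{T>0}\ell\big(Z(T,\omega(g_f)\phi)\big)\,e^{2\pi i\tr T\tau},
\]
where $g_\infty=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $\tau\coloneqq(ai+b)(ci+d)^{-1}$.

\begin{proposition}\label{pr:modular}
The series $F_{\ell,\phi}$ converges absolutely to a cusp form on $G(\dA)$ that is holomorphic of weight two. The map $\phi\mapsto F_{\ell,\phi}$ is $G(\dA_f)$-equivariant.
\end{proposition}

\begin{proof}
Kudla's generating series of codimension two also has terms indexed by singular positive semidefinite $T$. By definition, these are divisible by the first Chern class of the tautological line bundle, which on $M$ is the bundle of modular forms of weight $(1,1)$. Its twelfth power is trivialized on each component by $\Delta(z_1)\Delta(z_2)$, where $\Delta$ is the discriminant form. Hence the singular terms vanish in $\CH_0(M)_\dC$, and our series is Kudla's.

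We now use the modularity theorem \cite{Bor99,Zha09,BR15}; see also \cite[Theorem~A]{HM22}. For an even lattice $\Lambda$ in a space of signature $(n,2)$, it says that Kudla's series of codimension $r$, after applying any linear functional on the Chow group, converges to a holomorphic Siegel modular form of genus $r$ and weight $1+\frac n2$, with values in the dual of the Weil representation on functions on $(\Lambda^\vee/\Lambda)^r$. We take $n=r=2$. Every $\phi$ is such a function for some $\Lambda$. The level is immaterial, because special cycles are compatible with pullback under change of level \cite[Section~5]{Kud97}, and such a pullback is injective on Chow groups tensored with $\dC$.

Applying the theorem to all the functions $\omega(g_f)\phi$, we see that $F_{\ell,\phi}$ converges and is left invariant under $G(\dZ)$. By \eqref{eq:weil}, it is also left invariant under the rational points of the Siegel parabolic subgroup. These two groups generate $G(\dQ)$, so $F_{\ell,\phi}$ is an automorphic form, holomorphic of weight two. Its constant terms along the two maximal parabolic subgroups involve only Fourier coefficients with singular $T$, hence vanish. The equivariance is clear from the formula.
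\end{proof}

Let $K$ be an imaginary quadratic field, and take $z\in K\cap\fH^+$. We embed $K$ into $\Mat_2(\dQ)$ so that $K^\times$ is the stabilizer of $z$ in $\GL_2(\dQ)$. Let $Y_1$ be the connected component of $Y$ containing $x_0\coloneqq[z,1]$.

\begin{lem}\label{le:orbit}
Suppose that the discriminant of $K$ divides $N$. Then there exist $T>0$ and $\phi\in\cS$ such that the part of $Z(T,\phi)$ lying on $Y_1\times Y_1$ is a positive multiple of
\[
\sum_{y\in\Gal(\Qbar/\dQ(\mu_N))\cdot x_0}[(y,y)].
\]
\end{lem}

\begin{proof}
Take $\delta\in K\setminus\dQ$, and put $\xi\coloneqq(1,\delta)\in V^2$ and $T\coloneqq T(\xi)$, which is positive definite. The stabilizer of $\xi$ in $H$ is the torus $K^\times$, embedded diagonally. The points of $\cD$ orthogonal to both components of $\xi$ are $(z,z)$ and $(\bar z,\bar z)$.

Let $\Omega$ be the variety of pairs $x$ with $T(x)=T$. By Witt's theorem, $H(\dQ)$ acts transitively on $\Omega(\dQ)$. The orbit map $H\to\Omega$ is smooth and surjective with connected fibers, hence open on $\dA_f$-points. So $U_H\xi$ is open and compact in $\Omega(\dA_f)$. We may therefore find a $U_H$-stable open compact subset of $V(\dA_f)^2$ that meets $\Omega(\dA_f)$ exactly in $U_H\xi$. Let $\phi$ be its characteristic function. Then $\phi(h^{-1}\xi)\neq0$ if and only if $h\in\dA_{K,f}^\times U_H$, and we obtain
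\[
Z(T,\phi)=\sum_{t\in K^\times\backslash\dA_{K,f}^\times/(\dA_{K,f}^\times\cap U)}\Big([([z,t],[z,t])]+[([\bar z,t],[\bar z,t])]\Big).
\]

The point $[z,t]$ lies on $Y_1$ if and only if $\Nm t\in\dQ_{>0}\det U$. The point $[\bar z,t]$ lies on $Y_1$ if and only if $-\Nm t\in\dQ_{>0}\det U$. The latter never happens: the quadratic character of $K$, restricted to $\dA_f^\times$, is trivial on $\dQ_{>0}$, on $\det U$, and on norms, but not on $-1$.

By the reciprocity law for CM points, $\Gal(K^\ab/K)\simeq K^\times\backslash\dA_{K,f}^\times$ acts on the points $[z,t]$ by translation in $t$. We have $K\subseteq\dQ(\mu_N)$, and the subgroup defined by $\Nm t\in\dQ_{>0}\det U$ is $\Gal(K^\ab/\dQ(\mu_N))$. The lemma follows.
\end{proof}

\section{Theta dichotomy and the vanishing of special cycles}\label{ss:dichotomy}

In this section, we show that $\partial$ kills all special cycles. We need three results on the theta correspondence for $G$. For an irreducible cuspidal automorphic representation $\pi$ of $G(\dA)$ and a sufficiently large finite set $S$ of places, $L^S(s,\pi)$ denotes the partial standard $L$-function, of degree five.

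\begin{itemize}
\item[(a)] \emph{Theta dichotomy} \cite{KR05,SZ15}. Let $V^+$ and $V^-$ be the split and the anisotropic quadratic spaces over $\dQ_p$ of dimension four and square discriminant. Then no irreducible admissible representation of $G(\dQ_p)$ is a quotient of both $\cS((V^+)^2)$ and $\cS((V^-)^2)$. Indeed, the dimensions of first occurrence in the two Witt towers add up to at least $12$.

\item[(b)] \emph{Poles and theta lifts} \cite[Theorem~7.2.5]{KR94}; see also \cite{KRS92}. If $L^S(s,\pi)$ has a pole at $s=1$, then $\pi$ has a nonzero global theta lift to the orthogonal group of some quadratic space over $\dQ$ of dimension four and square discriminant.

\item[(c)] \emph{The spherical correspondence} \cite{How79,Ral82}. Let $p$ be odd, and let $\phi_p^\circ$ be the characteristic function of $\Mat_2(\dZ_p)^2$. Let $\rho$ be the homomorphism from the spherical Hecke algebra of $G(\dQ_p)$ to that of $\SO(V)(\dQ_p)$ that corresponds, under the Satake isomorphisms, to the inclusion $\SO_4(\dC)\subseteq\SO_5(\dC)$. Then $\omega(a)\phi_p^\circ=\omega(\rho(a))\phi_p^\circ$ for every $a$.
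\end{itemize}

We also need the analogue of (a) at the real place, for which we give a direct proof. Write $\mathfrak g=\mathfrak k\oplus\fp^+\oplus\fp^-$ for the complexified Lie algebra of $G(\dR)$, with respect to the maximal compact subgroup $\mathrm U(2)$.

\begin{lem}\label{le:real}
Let $\pi_\infty$ be an irreducible $(\mathfrak g,\mathrm U(2))$-module with a nonzero vector $v$ of type $\det^2$ that is killed by $\fp^-$. Then $\pi_\infty$ is not a quotient of the Weil representation attached to a real quadratic space of signature $(2,2)$.
\end{lem}

\begin{proof}
We use the Fock model $\dC[x,y]$, where $x$ and $y$ are $2$-by-$2$ matrices of variables. An element $k\in\mathrm U(2)$ sends $P(x,y)$ to $P(xk,y\tp{k}^{-1})$. Let $r_{ij}$ be the entries of $\tp{x}x$. There are elements $X_{ij}\in\fp^+$ acting by $r_{ij}+\Delta_{ij}$, where $\Delta_{ij}$ is a homogeneous second order differential operator in $y$ with constant coefficients.

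Grade both modules by the weight of the center of $\mathrm U(2)$, so that $x$ has weight $1$ and $y$ has weight $-1$. Since $\pi_\infty$ is generated by $v$ under $\fp^+$, all of its weights are at least $4$.

Suppose that $q\colon\dC[x,y]\to\pi_\infty$ is a surjective homomorphism. Choose a polynomial $P$ of type $\det^2$ with $q(P)=v$, of the least possible degree. By the first fundamental theorem of invariant theory, the $\SL_2$-invariants in $\dC[x,y]$ are generated by $\det x$, $\det y$, and the entries of $x\tp{y}$. These have types $\det$, $\det^{-1}$, and $1$, respectively. Hence $P$ is divisible by $(\det x)^2=r_{11}r_{22}-r_{12}^2$. Write $P=(\det x)^2P_0$, with $P_0$ of weight $0$. Then
\[
X_{11}(r_{22}P_0)-X_{12}(r_{12}P_0)=P-P',\qquad\deg P'<\deg P.
\]
The polynomials $r_{22}P_0$ and $r_{12}P_0$ have weight $2$, so $q$ kills them. Therefore $q(P')=v$. The component of $P'$ of type $\det^2$ also maps to $v$, which contradicts the choice of $P$.
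\end{proof}

\begin{proposition}\label{pr:pole}
Let $\pi$ be an irreducible cuspidal automorphic representation of $G(\dA)$. Suppose that $\pi_\infty$ is as in Lemma \ref{le:real}, and that $\pi_p$ is a quotient of $\cS(V(\dQ_p)^2)$ for every prime $p$. Then $L^S(s,\pi)$ has no pole at $s=1$.
\end{proposition}

\begin{proof}
Suppose that it has a pole, and let $V'$ be the quadratic space given by (b). After changing the sign of its quadratic form if necessary, every local component $\pi_v$ is a quotient of the Weil representation attached to $V'_v$. Since $V'$ has dimension four and square discriminant, it is similar to the norm form of a quaternion algebra $B$ over $\dQ$. The space $V'_v$ is split or anisotropic according as $B_v$ is split or not.

As $V$ is split, (a) implies that $B_p$ is split for every prime $p$. The number of ramified places of $B$ is even, so $B_\infty$ is split as well. Thus $V'_\infty$ has signature $(2,2)$, which contradicts Lemma \ref{le:real}.
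\end{proof}

\begin{theorem}\label{th:vanishing}
We have $\partial Z(T,\phi)=0$ for every $T>0$ and every $\phi\in\cS$.
\end{theorem}

\begin{proof}
Suppose that $\partial Z(T,\phi)\neq0$. Take $\sigma_1$, $\sigma_2$ and $\ell$ as in Lemma \ref{le:functional}(2), so that $F_{\ell,\phi}\neq0$. By Proposition \ref{pr:modular}, $F_{\ell,\phi}$ has nonzero orthogonal projection to some irreducible cuspidal automorphic representation $\pi$ of $G(\dA)$. Denote by $\Phi(\phi')$ the projection of $F_{\ell,\phi'}$ to $\pi$. Then $\Phi\colon\cS\to\pi$ is a nonzero $G(\dA_f)$-equivariant map, whose image consists of holomorphic forms of weight two.

We check the hypotheses of Proposition \ref{pr:pole}. The condition on $\pi_\infty$ holds because $\pi$ contains a holomorphic form of weight two. Composing $\Phi$ with the average over $U_H$, we obtain a nonzero equivariant map $\cS(V(\dA_f)^2)\to\pi$. Hence $\pi_p$ is a quotient of $\cS(V(\dQ_p)^2)$ for every prime $p$.

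Now we compute $L^S(s,\pi)$. Choose a pure tensor $\phi'\in\cS$ with $\Phi(\phi')\neq0$. Choose $S$ containing $\infty$ and the primes dividing $2N$, such that $\phi'_p=\phi_p^\circ$ for $p\notin S$. Fix $p\notin S$. Since the actions of $G(\dA_f)$ and $H(\dA_f)$ commute, \eqref{eq:hecke} and \eqref{eq:eigen} give
\begin{equation}\label{eq:relation}
\Phi(\omega(b)\phi')=\lambda_p(b)\Phi(\phi')\qquad\text{for }b\in\cH_{H,p}.
\end{equation}
The spherical Hecke algebra of $\SO(V)(\dQ_p)$ is the quotient of $\cH_{H,p}$ obtained by setting the scalar $p\in H(\dQ_p)$ equal to $1$. This scalar acts trivially on $\phi'$, so $\lambda_p$ factors through the quotient by \eqref{eq:relation}. The Satake parameter of the resulting character is $t(\sigma_{1,p})\otimes t(\sigma_{2,p})\in\SO_4(\dC)$, where $t(\sigma_{i,p})\in\GL_2(\dC)$ is that of $\sigma_{i,p}$.

By (c) and \eqref{eq:relation}, the spherical Hecke algebra of $G(\dQ_p)$ acts on the spherical vector $\Phi(\phi')$ by $\lambda_p\circ\rho$. Thus $\pi_p$ has Satake parameter $1\oplus(t(\sigma_{1,p})\otimes t(\sigma_{2,p}))$, and
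\[
L^S(s,\pi)=\zeta^S(s)\,L^S(s,\sigma_1\times\sigma_2).
\]
As $\sigma_1$ and $\sigma_2$ are unitary and cuspidal, the Rankin--Selberg factor is either nonzero or has a pole at $s=1$ \cite{Sha81}. In both cases $L^S(s,\pi)$ has a pole at $s=1$, which contradicts Proposition \ref{pr:pole}.
\end{proof}

\section{Consequences for zero-cycles}\label{ss:consequences}

In this section, we prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{th:cm}]
Let $K$ be the common CM field. The Galois conjugates of $x_1$ and $x_2$ are again CM points with field $K$, and an orbit of $\Gal(\Qbar/k)$ is a finite union of orbits of $\Gal(\Qbar/\dQ^\ab)$. So we may assume that $k=\dQ^\ab$.

Write $X_i=X_{U_i}$, and fix $z\in K\cap\fH^+$. As $\GL_2(\dQ)$ acts transitively on $K\setminus\dQ$, we have $x_i=[z,g_i]$ for some $g_i\in\GL_2(\dA_f)$. Let $L/\dQ$ be a finite Galois extension over which $x_1$ and $x_2$ are defined. Choose a multiple $N\geq3$ of the discriminant of $K$ such that $L\cap\dQ^\ab\subseteq\dQ(\mu_N)$, and such that the principal congruence subgroup $U$ of level $N$ satisfies $g_i^{-1}Ug_i\subseteq U_i$ for $i=1,2$.

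Put $x_0\coloneqq[z,1]\in X_U$. Since $\partial$ respects connected components, Lemma \ref{le:orbit} and Theorem \ref{th:vanishing} give
\[
\sum_{y\in\Gal(\Qbar/\dQ(\mu_N))\cdot x_0}\cls{y}\times\cls{y}=0.
\]
The morphism $f_i\colon X_U\to X_i$, $[w,g]\mapsto[w,gg_i]$, is defined over $\dQ$ and sends $x_0$ to $x_i$. We push this identity forward along $f_1\times f_2$, using \eqref{eq:functorial}. The left side becomes a positive multiple of the sum of $\cls{y_1}\times\cls{y_2}$ over the orbit of $(x_1,x_2)$ under $\Gal(\Qbar/\dQ(\mu_N))$. This is also its orbit under $\Gal(\Qbar/\dQ^\ab)$, as the two groups have the same image in $\Gal(L/\dQ)$. The theorem is proved.
\end{proof}

\begin{proposition}\label{pr:heegner}
Let $K$ be an imaginary quadratic field, $L/K$ a finite abelian extension, and $x_i\in X_i(L)$ CM points with field $K$ on two modular curves. For a character $\chi$ of $\Gal(L/K)$, put $D_\chi(x_i)\coloneqq\sum_{\tau\in\Gal(L/K)}\chi(\tau)^{-1}\cls{\tau x_i}$. Then
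\[
D_\chi(x_1)\times D_{\chi^{-1}}(x_2)=0\quad\text{in }\CH_0((X_1\times X_2)_\dC)_\dC.
\]
\end{proposition}

\begin{proof}
The left side equals $\sum_{\tau'}\chi(\tau')\sum_\tau\cls{\tau x_1}\times\cls{\tau\tau'x_2}$. Each inner sum vanishes by Theorem \ref{th:cm}, applied to $(x_1,\tau'x_2)$ and $k=K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:abelian}]
The variety $A$ is isogenous to a product of abelian varieties $A_f$, attached to newforms $f$ of weight two, trivial character, and level $N_f$ dividing $N$. Thus $L(s,A_K)$ is a product of $\dim A$ factors $L(s,f'/K)$, where $f'$ runs through the conjugates of these newforms. Each factor has root number $-1$, as the primes dividing $N$ split in $K$. By the hypothesis, each has a simple zero at $s=1$.

For $N'\mid N$, let $x_{N'}\in X_0(N')$ be a Heegner point of conductor one, and let $D_{N'}$ be the trace of $[x_{N'}]-[\infty]$ from the Hilbert class field to $K$. By the Gross--Zagier formula \cite{GZ86}, the image of $D_{N_f}$ in $A_f(K)$ is not torsion. By Kolyvagin's method \cite{KL89}, \cite[Theorem~3.2]{Nek07}, it then spans $A_f(K)_\dQ$ over the Hecke field of $f$. Hence $A(K)_\dQ$ is spanned by the points $u(D_{N'})$, with $N'\mid N$ and $u\colon J_0(N')\to A$ a homomorphism.

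We now use Beauville's decomposition \cite{Bea86}
\[
\CH_0(A_\dC)_\dQ=\bigoplus_{j\geq0}\CH_{(j)},
\]
which is a finite grading for the Pontryagin product $*$. Here $\CH_{(0)}=\dQ[0]$, and the Albanese map kills $\CH_{(j)}$ for $j\geq2$ and identifies $\CH_{(1)}$ with $A(\dC)_\dQ$. If $\gamma(P)\in\CH_{(1)}$ corresponds to $P$, then $[P]=\exp_*(\gamma(P))$.

Consider two points $P_i=u_i(D_{N_i})$ as above. Let $Z_i$ be the pushforward of the divisor $D_{N_i}$ along the morphism $X_0(N_i)\to A$, $x\mapsto u_i([x]-[\infty])$. Its component in $\CH_{(0)}$ is zero, and its component in $\CH_{(1)}$ is $\gamma(P_i)$. The cycle $Z_1*Z_2$ is a pushforward of $D_{N_1}\times D_{N_2}$, which vanishes by Proposition \ref{pr:heegner} with $\chi=1$. Taking the component in $\CH_{(2)}$, we find $\gamma(P_1)*\gamma(P_2)=0$.

By bilinearity, $\gamma(P)*\gamma(P')=0$ for all $P,P'\in A(K)$. Therefore $[P]=[0]+\gamma(P)$ for $P\in A(K)$, and $[P+P']-[P]-[P']+[0]$ vanishes in $\CH_0(A_\dC)_\dQ$. So it is torsion in $\CH_0(A_K)$.
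\end{proof}

To pass to Theorem \ref{th:elliptic}, we need one field $K$ that serves all the curves at once. For an elliptic curve $E$ over $\dQ$, denote by $E^d$ its quadratic twist by $d$, and by $s_2(E)$ the $\dZ_2$-corank of its $2^\infty$-Selmer group. The following results hold for every $E$.
\begin{itemize}
\item[(d)] The root number of $E$ is $(-1)^{s_2(E)}$ \cite{Mon96}.
\item[(e)] The nonzero integers $d$ with $s_2(E^d)\geq2$ have density zero \cite[Theorem~1.1]{Smi25}.
\item[(f)] If $s_2(E)=0$, then $L(1,E)\neq0$. This is due to OpenAI \cite{OAI26}. Burungale and Tian \cite{BT26} give another proof, which in its first version assumes that $\dQ(E[2])/\dQ$ is abelian.
\end{itemize}
That such results imply simultaneous nonvanishing is also observed in \cite{SNV26}. We include the short argument.

\begin{proposition}\label{pr:twist}
Let $E_1,\dots,E_n$ be elliptic curves over $\dQ$ of root number $-1$, and let $N$ be the product of their conductors. Then there is an imaginary quadratic field $\dQ(\sqrt d)$, in which every prime factor of $2N$ splits, such that $L(1,E_i^d)\neq0$ for every $i$.
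\end{proposition}

\begin{proof}
The negative squarefree integers $d$ for which all prime factors of $2N$ split in $\dQ(\sqrt d)$ have positive density. For such $d$, every $E_i^d$ has root number $+1$, so that $s_2(E_i^d)$ is even by (d). By (e), outside a set of density zero we have $s_2(E_i^d)=0$ for all $i$. Now apply (f).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:elliptic}]
The group $\CH_0(A)^\pt$ is the image of $\bigotimes_i\CH_0(E_i)$ under the exterior product, and $\CH_0(E_i)\simeq\dZ\oplus E_i(\dQ)$. So it is finitely generated by the Mordell--Weil theorem. The curves $E_i$ are modular \cite{BCDT01}, and by Gross--Zagier and Kolyvagin, $E_i(\dQ)$ has rank $\ord_{s=1}L(s,E_i)$. It remains to show that $R(A)$ is torsion.

If $E_i$ has rank zero, then all of its rational points have the same class in $\CH_0(E_i)_\dQ$. We may therefore discard these factors and assume that every $E_i$ has analytic rank one. Let $K=\dQ(\sqrt d)$ be as in Proposition \ref{pr:twist}. Its discriminant is odd, and
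\[
L(s,A_K)=\prod_{i=1}^nL(s,E_i)L(s,E_i^d)
\]
vanishes to order $n=\dim A$ at $s=1$. By Theorem \ref{th:abelian}, $R(A_K)$ is torsion, and hence so is $R(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:fields}]
For (1), $E_i$ has infinitely many quadratic twists of analytic rank one \cite{BFH90}. Their points of infinite order lie in distinct Galois eigenspaces of $E_i(\Qbar)_\dQ$, so $\Gamma_i$ has infinite rank. Applying Theorem \ref{th:elliptic} to the products $E_1^{d_1}\times E_2^{d_2}$ and using biadditivity, we see that $\{P_1,P_2\}$ is torsion. It is then zero over $\Qbar$ by Rojtman's theorem \cite{Roj80}. This means that
\[
[(P_1,P_2)]=[(P_1,0)]+[(0,P_2)]-[(0,0)].
\]
On the Kummer surface, the three points on the right give points on rational curves, and all such points have the same class \cite{BV04}. Hence the image of $(P_1,P_2)$ has this class too.

For (2), let $x_i$ be a Heegner point, of the same conductor as $\chi$, on the modular curve $X_0(N_i)$ that parametrizes $E_i$. We have $L(s,E_{2,K},\chi)=L(s,E_{2,K},\chi^{-1})$. By the Gross--Zagier formula for ring class characters \cite[Theorem~1.1]{CST14}, the images of $D_\chi(x_1)$ in $E_1(K^\ab)_\dC^\chi$ and of $D_{\chi^{-1}}(x_2)$ in $E_2(K^\ab)_\dC^{\chi^{-1}}$ are nonzero. By \cite{BD90} and \cite[Theorem~3.2]{Nek07}, they span these two spaces. The assertion follows by pushing Proposition \ref{pr:heegner} forward to $E_1\times E_2$.
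\end{proof}

\end{document}
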